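\documentclass{amsart}
\usepackage{amsfonts,latexsym,amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{teorema}{Theorem}[section]
\newtheorem{propo}[teorema]{Proposition}
\newtheorem{lema}[teorema]{Lemma}
\newtheorem{coro}[teorema]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[teorema]{Definition}

\theoremstyle{remark}
\newtheorem{nota}[teorema]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\om}{\omega}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bo}{{\mathbf 0}}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Foliations that are not limits of algebraic ones]{On codimension one foliations that are not limits of algebraic ones}
\author{Claude}
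\date{Autonomous unpublished manuscript}


\begin{abstract}
We will construct a codimension one holomorphic foliation on the polydisc of $\CC^k$, $k\geq 3$, that cannot be approximated uniformly on compact sets by polynomial integrable 1-forms, nor by pull-backs of integrable forms on algebraic manifolds. This gives a negative answer to the polynomial case of a problem of Dinh and Sibony, which goes back to Bogomolov. The singularities of the foliation are pull-backs of two plane saddles, whose formal invariants satisfy $\mu_1\mu_2=-\pi^2/2$ for every nearby foliation.
\end{abstract}

\maketitle

\section{Preliminaries and statement of the results}

This paper studies Runge's theorem for the Frobenius equation, and it has two parts. In the first one we will build a foliation on a polydisc for which two local invariants are tied by a relation that no small perturbation can break. In the second one we will see that an algebraic foliation cannot satisfy that relation. Let us begin with the problem, and with the facts about singularities that will be needed.

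We denote by $\DD^k$ the unit polydisc of $\CC^k$, and by $\Qb$ the field of algebraic numbers. A holomorphic 1-form $\om$ is \emph{integrable} if $\om\wedge d\om=0$. When its zero set $\Sing(\om)$ has codimension at least two, it defines a codimension one foliation. In an affine chart, every codimension one foliation of $\PP^k$ is defined by a polynomial integrable form.

In their list of open problems, T.-C. Dinh and N. Sibony consider a foliation $\FF$ of $\DD^k$ given by holomorphic 1-forms $\alpha_j$, independent at a generic point and satisfying the Frobenius condition. They ask \cite[Problem 11.1]{DS}:
\begin{quote}
Is it always possible to approximate the foliation $\FF$ by foliations in $\CC^k$ or $\PP^k$? More precisely, is it always possible to approximate the forms $\alpha_j$, uniformly on compact sets of $\DD^k$, by entire forms (resp. polynomial forms) $\alpha_{j,n}$ which still satisfy the above Frobenius condition?
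\end{quote}
They trace the question to F. Bogomolov \cite{Bogomolov}. Approximation by Nash foliations is also considered in \cite{DG}. For a single form, the Frobenius condition is written in \cite{DS} as $d\om=\beta\wedge\om$, with $\beta$ holomorphic. At singular points this is stronger than integrability. Our example will satisfy the strong condition, and we will exclude approximations that satisfy only the weak one, so both readings are covered.

The answer is clearly positive in dimension two, where every 1-form is integrable, and for closed forms. For foliations given by submersions, see \cite{Forstneric}. There are germs of plane foliations that are not equivalent to algebraic ones \cite{GT,Ramirez}, but they are limits of polynomial forms. We know of no earlier example where approximation fails.

One of our tools is the idea used by Fern\'andez-S\'anchez, Mozo-Fern\'andez and Neciosup in \cite{FMN} to describe cuspidal foliations: Loray's preparation theorem, together with integrability, makes a form with non-zero linear part a pull-back from the plane. We recall the argument.

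\begin{propo}[\cite{Kupka,Loray,FMN}] \label{pullback}
Let $\om$ be a germ of integrable holomorphic 1-form in $(\CC^n,\bo)$, with non-zero 1-jet and with singular set of codimension at least two. Then $\om=e\cdot\Lambda^\ast\eta_0$, where $e$ is a unit, $\Lambda:(\CC^n,\bo)\to(\CC^2,\bo)$ is holomorphic, and $\eta_0$ is a holomorphic 1-form in two variables.
\end{propo}

\begin{proof}
If $\om(\bo)\neq 0$ this is Frobenius' theorem, and if $d\om(\bo)\neq 0$ it is Kupka's. Otherwise the linear part of $\om$ is $dQ$, with $Q$ a non-zero quadratic form. Choose coordinates $(\bx,z)$ with $Q(\bo,z)\not\equiv 0$. By \cite[Theorem 1 and Corollary 3]{Loray}, after changing the variable $z$ and multiplying by a unit,
$$
\om=zdz+df_0(\bx)+z\,df_1(\bx).
$$
Integrability means $df_0\wedge df_1=0$. By \cite{MM}, $f_0$ and $f_1$ are then holomorphic functions of a single germ $f(\bx)$, and we take $\Lambda=(f,z)$.
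\end{proof}

Replacing $e$, $\Lambda$ and $\eta_0$ by Taylor polynomials does not destroy integrability. So, we have:

\begin{coro} \label{local}
On a small polydisc, such a germ is a uniform limit of polynomial integrable forms.
\end{coro}

The Proposition also reduces the local invariants of $\om$ to those of a plane singularity, and we will use one of them. A germ $g\in\Diff(\CC,0)$ tangent to the identity is $\exp(\xi(w)\partial_w)$ for a unique $\xi\in w^2\CC[[w]]$. If $g\neq\id$, its \emph{iterative residue}
$$
\rho(g)=\Res_{w=0}\frac{dw}{\xi(w)}
$$
is invariant under formal conjugation. We will call \emph{resonant saddle} a germ of 1-form in $(\CC^2,\bo)$ whose linear part is $ydw+wdy$ in suitable coordinates. It has two smooth transverse separatrices. The following facts can be read in \cite{MR} (for the first one, see also \cite{PY}):
\begin{enumerate}
\item Every germ tangent to the identity is conjugate to the holonomy of the separatrix $w=0$ of some resonant saddle $ydw+w(1+\cdots)dy$.
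\item A resonant saddle is formally equivalent to its Poincar\'e--Dulac form $ydw+w(1+A(yw))dy$, with $A\in u\CC[[u]]$. The holonomy of $w=0$ is formally conjugate to $\exp(-2\pi i\,uA(u)\partial_u)$.
\end{enumerate}
For a separatrix with holonomy $g\neq\id$, define
$$
\mu=2\pi i\,\rho(g)=-\Res_{u=0}\frac{du}{uA(u)} .
$$
Once the linear part is diagonalized, the Poincar\'e--Dulac reduction uses only rational operations on the coefficients. Hence:
\begin{equation} \label{algebraico}
\text{if the saddle has Taylor coefficients in $\Qb$, then $\mu\in\Qb$.}
\end{equation}

We will exclude a class of forms much larger than the polynomial ones.

\begin{defin}
A 1-form on $\DD^k$ is \emph{of algebraic origin} if it can be written as $F\cdot\Phi^\ast\eta$, where $\eta$ is a regular integrable 1-form on a smooth complex algebraic variety $X$ of any dimension, $\Phi:\DD^k\to X$ is a holomorphic map, and $F$ is a holomorphic function.
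\end{defin}

Polynomial integrable forms are of this type. So are integrable forms with Nash coefficients: take as $X$ the smooth part of the normalization of the Zariski closure of the graph of the coefficients. Foliations of projective manifolds are also included. They are given by forms with values in a line bundle, which become ordinary 1-forms on the associated $\CC^\ast$-bundle, and maps from $\DD^k$ lift to that bundle.

The main result of the paper is:

\begin{teorema} \label{principal}
For every $k\geq 3$ there exists an integrable holomorphic 1-form $\om$ on $\DD^k$ such that:
\begin{enumerate}
\item $\Sing(\om)$ is smooth of codimension two, and $d\om=\beta\wedge\om$ for a holomorphic 1-form $\beta$ on $\DD^k$.
\item Near each point, $\om$ is a uniform limit of polynomial integrable forms.
\item There exist a compact set $K\subset\DD^k$ and $\varepsilon>0$ such that $\sup_K|\om'-\om|\geq\varepsilon$ for every form $\om'$ of algebraic origin.
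\end{enumerate}
In particular, $\om$ is not a limit of polynomial integrable forms.
\end{teorema}

It will be deduced from the following rigidity statement.

\begin{teorema} \label{rigidez}
There exist an integrable holomorphic 1-form $\om$ on $\DD^3$, a closed polydisc $K\subset\DD^3$ and $\varepsilon>0$ such that:
\begin{enumerate}
\item $\Sing(\om)$ consists of two disjoint smooth curves. Near them $\om$ is, up to a unit, the pull-back of a resonant saddle by a submersion. Moreover, $d\om=\beta\wedge\om$ with $\beta$ holomorphic on $\DD^3$.
\item Let $\om'$ be an integrable form, holomorphic near $K$, with $\sup_K|\om'-\om|<\varepsilon$. Then the restriction of $\om'$ to the plane $x=0$, where $x$ is the first coordinate, has two resonant saddles in $K$. Each has a separatrix with non-trivial holonomy, and the invariants of these separatrices satisfy
$$
\mu_1\mu_2=-\frac{\pi^2}{2}.
$$
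\end{enumerate}
\end{teorema}

The foliation is obtained by gluing pull-backs of plane singularities along a prescribed separatrix. The fundamental group of the corresponding leaf imposes relations on the holonomy, and these fix the product of two iterative residues. The factor $2\pi i$ between $\rho$ and $\mu$ then brings in $\pi^2$. Proposition \ref{pullback} is used again at the end, to move the invariants to algebraic points of $X$.

Several ingredients are borrowed. The rigidity of the relation $hgh^{-1}=g^n$ is classical (see \cite{CM,BW}). Curves with prescribed braid monodromy are due to Rudolph \cite{Rudolph}, and the realization of holonomy by gluing follows Lins Neto \cite{LN}. The use of a transcendence theorem to compare an equation with its monodromy is in the spirit of Simpson \cite{Simpson}.

Let us point out the limits of the result. It settles the polynomial, or projective, case of the problem, in the smallest possible dimension. It does not decide the approximation by entire forms. Also, the proof needs the two singular curves, so it does not apply to non-singular foliations.

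\section{A rigid system of relations}

Consider the germs
$$
h(w)=\frac w2,\qquad g_1(w)=\frac{w}{1-w},\qquad g_2(w)=\frac{w}{\sqrt{1-2w^2}}.
$$
We have $g_1=\exp(w^2\partial_w)$ and $g_2=\exp(w^3\partial_w)$, and
$$
hg_1h^{-1}=g_1^2,\qquad hg_2h^{-1}=g_2^4,
$$
where products are compositions. Take five letters $a_0,a_1,a_2,m_1,m_2$, write $\gamma_i=a_ia_0^{-1}$ for $i=1,2$, and define the words
\begin{align*}
W_1&=a_0\gamma_1a_0^{-1}\gamma_1^{-2}, & W_3&=m_1^{-1}\gamma_1\gamma_2,\\
W_2&=a_0\gamma_2a_0^{-1}\gamma_2^{-4}, & W_4&=m_2^{-1}\gamma_2\gamma_1\gamma_2\gamma_1^{-1}.
\end{align*}
Let
$$
G=\langle a_0,a_1,a_2,m_1,m_2\ |\ W_ia_jW_i^{-1}=a_j,\ \ 1\leq i\leq 4,\ j=0,1\rangle .
$$
We impose commutations, instead of $W_i=1$, because these relations can be realized in the complement of a curve. The assignment
$$
a_0\mapsto h,\quad a_1\mapsto g_1h,\quad a_2\mapsto g_2h,\quad m_1\mapsto g_1g_2,\quad m_2\mapsto g_2g_1g_2g_1^{-1}
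$$
sends every $W_i$ to the identity. So, it defines a homomorphism $H:G\to\Diff(\CC,0)$.

Fix a small disc centered at $0$ where these five germs are defined and injective. A \emph{perturbation} of $H$ will be a family of five holomorphic maps $a'_0,a'_1,a'_2,m'_1,m'_2$ on this disc, uniformly close to the given ones, that satisfy the eight relations of $G$ near $0$. They are not assumed to fix $0$. By analytic continuation, the relations hold on a disc that does not depend on the perturbation.

\begin{lema} \label{relaciones}
There is a neighbourhood $V$ of $0$ with the following property. For every small enough perturbation of $H$, each of $m'_1$, $m'_2$ has exactly one fixed point in $V$. There they are tangent to the identity and different from it, and
$$
\rho(m'_1)\,\rho(m'_2)=\frac18 .
$$
\end{lema}

\begin{proof}
The map $a'_0$ has an attracting fixed point near $0$, and its Koenigs coordinate depends continuously on it. So, we may assume that $a'_0(w)=tw$, with $t$ close to $1/2$.

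Let $W'$ be one of the words $W_i$, evaluated in the perturbed maps. It is close to the identity and commutes with $w\mapsto tw$. Comparing power series, $W'(w)=\kappa w$, with $\kappa\neq 0$. It also commutes with $a'_1=\sum c_jw^j$, where $c_2$ is close to $1/4$. Then $c_2\kappa^2=c_2\kappa$, so $\kappa=1$. Hence the four words give the identity.

Put $\gamma'_i=a'_i(a'_0)^{-1}$, which is close to $g_i$. Let $(\gamma,n)$ be $(\gamma'_1,2)$ or $(\gamma'_2,4)$. We have just seen that
\begin{equation} \label{BS}
t\,\gamma(w)=\gamma^n(tw).
\end{equation}
As the perturbation tends to zero, $\gamma(0)$ tends to $0$, and the derivative of $\gamma$ at points tending to $0$ tends to $1$. Therefore $\gamma^n(0)=(n+o(1))\gamma(0)$. Taking $w=0$ in \eqref{BS}, we get $\gamma(0)=0$. Differentiating \eqref{BS}, the multiplier of $\gamma$ is an $(n-1)$-th root of unity, so it equals $1$.

Write $\gamma=\exp(\xi\partial_w)$, with $\xi=\sum_{j\geq 1}\xi_jw^{j+1}$. Now \eqref{BS} says that
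$$
(t^{-j}-n)\,\xi_j=0,\qquad j\geq 1.
$$
For $\gamma'_1$ we have $\xi_1\neq 0$, which forces $t=1/2$. It follows that
$$
\gamma'_1=\exp(pw^2\partial_w),\qquad \gamma'_2=\exp(qw^3\partial_w),
$$
with $p$ and $q$ close to $1$.

The bracket of these two vector fields has order four, so
$$
m'_1=\gamma'_1\gamma'_2=\exp\big((pw^2+qw^3+O(w^4))\partial_w\big),\qquad \rho(m'_1)=-\frac{q}{p^2}.
$$
The image of $qw^3\partial_w$ by $\gamma'_1(w)=w/(1-pw)$ is $\dfrac{qw^3}{1+pw}\partial_w$, and its bracket with $qw^3\partial_w$ has order six. So,
$$
m'_2=\gamma'_2\cdot\gamma'_1\gamma'_2(\gamma'_1)^{-1}=\exp\big(q(2w^3-pw^4+p^2w^5+O(w^6))\partial_w\big),
$$
and
$$
\rho(m'_2)=\frac1{2q}\left(\frac{p^2}{4}-\frac{p^2}{2}\right)=-\frac{p^2}{8q}.
$$
The product of the two residues is $1/8$.

Finally, $m'_1-\id$ and $m'_2-\id$ vanish at the origin with orders two and three, the same as for $H(m_1)$ and $H(m_2)$. By Rouch\'e's theorem, they have no other zeros in a fixed neighbourhood $V$.
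\end{proof}

\section{Construction of the foliation}

Loops will be multiplied in the order that makes holonomy a homomorphism. The construction has three steps.

\begin{description}
\item[Step I] \emph{A smooth curve whose complement has group $G$.}

Mark the points $1,\ldots,n$ in the $y$-plane, and take a base point below the real axis. Let $c_j$ be the positive meridian that reaches $j$ along a segment. A simple arc joining two marked points, and avoiding the others, determines a relation: it identifies the two meridians of its ends, carried along the arc to one of its interior points. We will use two kinds of arcs from $j$ to $l$:
\begin{itemize}
\item An arc passing below all the intermediate points gives $c_j=c_l$.
\item An arc passing above one intermediate point $i$, and below the others, gives $c_j=c_i^{\sigma}c_lc_i^{-\sigma}$. The sign $\sigma=\pm1$ depends only on the conventions.
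\end{itemize}

Reserve five consecutive points for $a_0,a_1,a_2,m_1,m_2$. Consider one of the relations $WaW^{-1}=a$ of $G$, and write $W=s_N^{e_N}\cdots s_1^{e_1}$, where the $s_\nu$ are among the five letters and $e_\nu=\pm1$. For each $\nu$, add a new point on each side of the five reserved ones, and join them by an arc of the second kind passing above $s_\nu$. If the two new meridians are called $d_\nu$ and $d'_\nu$ in the suitable order, its relation is
$$
d'_\nu=s_\nu^{e_\nu}d_\nu s_\nu^{-e_\nu}.
$$
Add arcs of the first kind that impose $d_1=a$, $d_{\nu+1}=d'_\nu$ and $d'_N=a$. Do this for the eight relations, drawing the arcs once all the points have been placed. Eliminating the new meridians, the group defined by all the arcs is $G$. Observe that every new meridian is conjugate to $a_0$ or $a_1$, and that no arc ends at the points of $m_1$ and $m_2$.

Let us realize these arcs by a curve, as in \cite{Rudolph}. Let $T\subset\CC$ be a star of segments issuing from $0$, one for each arc, with a small closed disc attached at the end of each segment. We define a continuous map $x\mapsto f_x$, from $T$ to the monic polynomials of degree $n$ in $y$. At $x=0$ it is $\prod(y-j)$. Along each segment, the two ends of the corresponding arc approach each other along that arc. On the final disc, the map is holomorphic and crosses the discriminant once, transversally, at a polynomial where these two roots have merged.

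By Mergelyan's theorem we can approximate this map on $T$ by a polynomial one, with the same value at $0$. The discriminant of the new family has one simple zero in each disc, and no other zero in a thin simply connected neighbourhood $\Delta$ of $T$. We take $\Delta$ with analytic boundary, and identify it with the unit disc, keeping the origin.

The curve $C=\{f_x(y)=0\}$ is smooth. Its projection to $\Delta$ has only simple branch points, and their vanishing arcs are the prescribed ones. Let $B=\Delta\times\Delta'$, where $\Delta'$ is a large disc containing the base point and all the roots. By the Zariski--van Kampen theorem,
$$
\pi_1(B\setminus C)=G,
$$
and the five generators are meridians lying in the line $x=0$. Moreover, $C$ is a disjoint union $C_0\cup C_1\cup C_2$. For $i=1,2$, $C_i$ is a graph $y=y_i(x)$ with meridian $m_i$. Every meridian of $C_0$ is conjugate to $a_0$, $a_1$ or $a_2$. Let $\varphi=0$ be a reduced equation of $C_0$. We are free to shrink $B$ slightly without changing any of this.

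\smallskip

\item[Step II] \emph{A foliation with separatrix $B\times\{0\}$ and holonomy $H$.}

Over $B\setminus C$, consider the suspension of $H$. It is a germ of fibration in discs along a zero section, with a foliation that is transverse to the fibres and has the zero section as a leaf. Cover $C$ by open sets $U$ of two types, and put on $U\times(\CC,0)$ the pull-back of a plane foliation:
\begin{itemize}
\item If $U$ is a small bidisc around a point of $C_0$, in coordinates where $\varphi$ is one of the variables, take $\varphi\,dw-\lambda w\,d\varphi$, with $e^{2\pi i\lambda}=1/2$.
\item If $U$ is a thin tube $|y-y_i(x)|<\delta_0$ around $C_i$, take the pull-back by $(y-y_i(x),w)$ of a resonant saddle $ydw+w(1+\cdots)dy$ with holonomy $H(m_i)$.
\end{itemize}
The tubes are chosen disjoint from all the other sets $U$.

In both cases, $\pi_1(U\setminus C)$ is generated by a meridian, and the holonomy of the model is conjugate to that of the suspension. For the first type this is Koenigs' theorem, as $H(a_0)$, $H(a_1)$ and $H(a_2)$ have multiplier $1/2$. Lifting paths, we obtain a fibre-preserving isomorphism over $U\setminus C$ between the model and the suspension.

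Two models of the first type differ then by a fibre-preserving automorphism of $\varphi\,dw-\lambda w\,d\varphi$. Near $C_0$, it commutes on each fibre with the holonomy $w\mapsto w/2$. So, it is the multiplication of $w$ by a constant, and it extends across $C_0$.

Hence all these germs glue. After shrinking $B$ and the fibres, we get a foliated threefold that contains $B$ as a closed submanifold, with a holomorphic retraction onto it. By Siu's theorem \cite{Siu}, $B$ has a Stein neighbourhood. Its conormal bundle is trivial, so Cartan's Theorem B gives a function $w$ vanishing exactly to first order along $B$. The retraction and $w$ are coordinates near $B$.

Shrinking once more, we obtain a foliation on $B\times\{|w|<r\}$, defined by a holomorphic form $\Omega$, with singular set $C\times\{0\}$. The surface $w=0$ is a separatrix, and its holonomy is $H$ in a suitable coordinate of the fibre over the base point. Near the hypersurface $\varphi=0$ we have, up to a unit,
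\begin{equation} \label{lineal}
\Omega=\varphi\,d\tilde w-\lambda\tilde w\,d\varphi,
\end{equation}
where $\tilde w$ is a local coordinate in the fibres that vanishes exactly on $w=0$.

\smallskip

\item[Step III] \emph{Removing the singular curve $C_0\times\{0\}$.}

Represent the five generators by loops in the line $x=0$. For $m_i$, use a path, followed by a small circle $|y-y_i(0)|=\delta$, and the same path backwards. Choose homotopies in $B\setminus C$ for the eight relations. Let $K_0\subset B\setminus C_0$ be a compact set containing the loops, the homotopies, and the closed discs bounded by the two circles.

Take $R>0$ such that $R|\varphi|>1$ on $K_0\cup C_1\cup C_2$. Then take $\varepsilon_0>0$ such that $\varepsilon_0(1+R|\varphi|)<r$ on $B$. On the polydisc $P=B\times\{|v|<R\}$, define
$$
\Psi(x,y,v)=\big(x,\,y,\,\varepsilon_0(1-\varphi(x,y)\,v)\big),\qquad \om=\Psi^\ast\Omega .
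$$
After rescaling $y$ and $v$, $P$ is $\DD^3$.
\end{description}

\section{Proof of Theorem \ref{rigidez}}

Where $\varphi\neq 0$, the map $\Psi$ is an open embedding, and we will use $(x,y,w)$ as coordinates on that part of $P$. A point with $\varphi=0$ is sent to $w=\varepsilon_0\neq 0$. By \eqref{lineal}, at such a point $\om$ is a non-zero multiple of $d\varphi$, which does not vanish. So, $\Sing(\om)$ consists of the two curves
$$
\{(x,y)\in C_i,\ v=1/\varphi(x,y)\},\qquad i=1,2,
$$
and near them $\om$ is the pull-back of a resonant saddle by a submersion, up to a unit.

At a regular point, $d\om=\beta\wedge\om$ for a local holomorphic form $\beta$. The same is true for a resonant saddle: its differential vanishes at the origin, and its two coefficients generate the maximal ideal. This property is kept under pull-backs and multiplication by units. So, $d\om$ is a section of the image of the morphism of coherent sheaves $\beta\mapsto\beta\wedge\om$. By Cartan's Theorem B, $\beta$ can be chosen holomorphic on $P$. This proves (1).

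By the choice of $R$, the set $K_0\times\{w=0\}$ is a compact subset of $P$. Let $K\subset P$ be a closed polydisc that contains it in its interior, and let $\om'$ be integrable and close to $\om$ on $K$.

Near $w=0$, over the chosen loops and homotopies, $\om$ is transverse to the lines $(x,y)=\text{const}$, and so is $\om'$. Lifting the five loops to the leaves of $\om'$, we get five holomorphic maps
$$
a'_0,\ a'_1,\ a'_2,\ m'_1,\ m'_2,
$$
defined on a fixed disc of the fibre over the base point. They tend to the images of the generators by $H$ when $\om'$ tends to $\om$. The homotopies can also be lifted, starting at any point of a smaller fixed disc. Since $\om'$ is integrable, the end point of a lift does not change along a homotopy. So, the five maps satisfy the relations of $G$, and Lemma \ref{relaciones} applies to them.

Consider now the plane $x=0$. The restriction of $\om$ has a resonant saddle at $(y,w)=(y_i(0),0)$, with separatrix $w=0$. The restriction of $\om'$ has then a non-degenerate singular point $P_i$ nearby, with quotient of eigenvalues close to $-1$. By the stable manifold theorem, with continuous dependence on the equation, it has a separatrix $S_i$ that is a graph over $|y-y_i(0)|\leq\delta$, and that tends to $w=0$ when $\om'$ tends to $\om$.

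The lift of the circle $|y-y_i(0)|=\delta$ contained in $S_i$ is closed. Carrying it to the base point, we obtain a fixed point of $m'_i$ in the neighbourhood $V$ of Lemma \ref{relaciones}, and the germ of $m'_i$ there is conjugate to the holonomy of $S_i$. By the Lemma, this is the only fixed point in $V$, and its multiplier is $1$. So, the quotient of eigenvalues at $P_i$ is an integer, and it must be $-1$. Hence $P_i$ is a resonant saddle, $S_i$ has non-trivial holonomy, and
$$
\mu_1\mu_2=(2\pi i)^2\rho(m'_1)\,\rho(m'_2)=-\frac{\pi^2}{2}.
$$
This proves (2). \qed

\begin{nota}
Step III is only needed to obtain a holomorphic $\beta$. Along $C_0\times\{0\}$ we have $\Omega=0$ and $d\Omega\neq 0$, so no such $\beta$ exists for $\Omega$. The map $\Psi$ avoids this curve, but it keeps the leaf $B\setminus C$ and its holonomy.
\end{nota}

\section{The algebraic case}

We will use the standard fact that, in a variety defined over $\Qb$, the $\Qb$-points are dense for the usual topology. The first Lemma extends \eqref{algebraico} to plane sections that need not be algebraic.

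\begin{lema} \label{seccion}
Let $\eta$ be a regular integrable 1-form on a smooth variety $X$, both defined over $\Qb$. Let $\iota:(\CC^2,\bo)\to X$ be a holomorphic germ such that $\iota^\ast\eta$ is a resonant saddle. If one of its separatrices has non-trivial holonomy, then its invariant $\mu$ is an algebraic number.
\end{lema}

\begin{proof}
Let $O=\iota(\bo)$. The form $\iota^\ast\eta$ has non-zero linear part and an isolated zero. So, $\eta$ has non-zero 1-jet at $O$, and it does not vanish on a hypersurface through $O$. By Proposition \ref{pullback}, $\eta=e\cdot\Lambda^\ast\eta_0$ near $O$. Put $L=\Lambda\circ\iota$, so that $\iota^\ast\eta$ is a unit times $L^\ast\eta_0$.

If $\eta_0(\bo)\neq 0$, the saddle has a non-constant holomorphic first integral. The holonomy preserves it and is tangent to the identity, so it is the identity, against the hypothesis.

Hence $\eta_0(\bo)=0$, and the linear part of $L^\ast\eta_0$ is the pull-back of that of $\eta_0$ by the differential of $L$. As it is non-degenerate, $L$ is a local biholomorphism. So, $\eta_0$ is equivalent to the given saddle, $\Lambda$ is a submersion, and $\Sing(\eta)=\Lambda^{-1}(\bo)$ near $O$.

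The set $\Sing(\eta)$ is defined over $\Qb$, so it has a $\Qb$-point close to $O$. At this point take local coordinates that are regular functions defined over $\Qb$, and a coordinate plane transverse to $\Sing(\eta)$. The restriction of $\eta$ to this plane has Taylor coefficients in $\Qb$. It is equivalent to $\eta_0$, because $\Lambda$ maps the plane isomorphically onto $(\CC^2,\bo)$. The result follows from \eqref{algebraico}.
\end{proof}

\begin{lema} \label{densidad}
Let $\om'=F\cdot\Phi^\ast\eta$ be a form of algebraic origin on $\DD^3$, and let $K\subset\DD^3$ be compact. Then $\om'$ is a uniform limit on $K$ of forms $F\cdot\Phi_t^\ast\eta_t$, where $\eta_t$ is a regular integrable form on a smooth variety $X_t$, both defined over $\Qb$, and $\Phi_t$ is a holomorphic map from a neighbourhood of $K$ to $X_t$.
\end{lema}

\begin{proof}
The variety $X$ and the form $\eta$ are defined over a finitely generated $\Qb$-subalgebra of $\CC$. Localizing it, we obtain a smooth variety $Y$, a smooth morphism $\mathcal X\to Y$ and a relative 1-form, integrable on the fibres, all defined over $\Qb$. The pair $(X,\eta)$ is the fibre over some $t_0\in Y(\CC)$. Denote by $(X_t,\eta_t)$ the other fibres.

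The graph of $\Phi$ is a Stein submanifold of $\DD^3\times\mathcal X(\CC)$, so it has a Stein neighbourhood \cite{Siu}. The projection to $\DD^3\times Y(\CC)$ is a submersion. By Cartan's Theorem B, the coordinate vector fields of $Y$ near $t_0$ lift to holomorphic vector fields near the graph, with zero component along $\DD^3$.

Composing their flows, we move the part of the graph lying over a neighbourhood of $K$. For $t$ near $t_0$, this gives maps $\Phi_t$ with values in $X_t$, holomorphic in $t$, with $\Phi_{t_0}=\Phi$. It is enough to let $t$ tend to $t_0$ through $\Qb$-points of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{principal}]
Suppose first that $k=3$, and take $\om$, $K$ and $\varepsilon$ from Theorem \ref{rigidez}. Statement (1) is contained in that Theorem. The form $\om$ has non-zero 1-jet at every point, so (2) follows from Corollary \ref{local}.

Assume that $\om'=F\cdot\Phi^\ast\eta$ is of algebraic origin, and that $\sup_K|\om'-\om|<\varepsilon$. By Lemma \ref{densidad}, we may suppose that $X$ and $\eta$ are defined over $\Qb$, the map $\Phi$ being now defined only near $K$. By Theorem \ref{rigidez}, the restriction of $\om'$ to the plane $x=0$ has two resonant saddles $P_1$, $P_2$, with $\mu_1\mu_2=-\pi^2/2$.

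These zeros are isolated in the plane, so $F$ does not vanish at them. Lemma \ref{seccion}, applied to the restrictions of $\Phi$ to the plane at $P_1$ and $P_2$, shows that $\mu_1$ and $\mu_2$ are algebraic numbers. Then $\pi^2$ is algebraic, which contradicts Lindemann's theorem. This proves (3).

For $k>3$, take the pull-back of $\om$ by the projection $\DD^k\to\DD^3$, and the compact set $K\times\{\bo\}$. Statements (1) and (2) are preserved. The restriction to $\DD^3\times\{\bo\}$ of a form of algebraic origin is again of algebraic origin, so (3) follows from the case $k=3$.
\end{proof}

\end{document}
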